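\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{palatino}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fl}{\mathrm{fl}}

\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[The small ball inequality with the sharp exponent]{The small ball inequality for multi-parameter Haar sums with the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the small ball conjecture for $d$-parameter Haar functions, up to a power of $\log n$, for every $d \ge 3$. The proof constructs a non-product test measure by prescribing its conditional cumulants. We deduce that any $M$ points in the unit cube have discrepancy at least $(\log M)^{d/2-o(1)}$, and we determine the small deviation exponent of the Brownian sheet.
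\end{abstract}

\maketitle

\section{Introduction}
We consider sums of Haar functions $h_R$ indexed by the dyadic rectangles $R \subset [0,1)^d$, $d \ge 3$, and normalized by $|h_R| = \chi_R$. The goal is the following lower bound for their uniform norm:
\begin{displaymath}
\Big\| \sum_{|R| \ge 2^{-n}} \alpha_R h_R \Big\|_\infty \ge \frac{c_d}{n^{(d-2)/2} (\log n)^{4(d-1)}} \sum_{|R| = 2^{-n}} |\alpha_R| |R|.
\end{displaymath}
The small ball conjecture is the same inequality without the logarithm. Random coefficients show that the power of $n$ cannot be lowered. So we obtain the sharp exponent in every dimension, but we do not reach the conjecture in its exact form. We also prove the corresponding bounds for the discrepancy of point sets and for the Brownian sheet. Section \ref{sec:def} contains the precise statements.

The representation theorem of Martikainen \cite{Ma}, extended to any number of parameters by Ou \cite{Ou}, reduces product singular integrals to operators acting on the coefficients of such sums. The reduction is effective because the norms in $L^p$, $1<p<\infty$, and in the product BMO of Chang and Fefferman \cite{CF} can be read off from the moduli of the coefficients. The space $L^\infty$ is where this principle stops. Suppose that $\alpha_R = \pm 1$ for $|R| = 2^{-n}$ and $\alpha_R = 0$ otherwise. Then all the norms just mentioned are comparable to $n^{(d-1)/2}$, and so is the norm of the full paraproduct having this sum as its symbol. The conjecture says that the supremum is larger by a factor $\sqrt n$, whatever the signs are. It is the basic question about what the multi-parameter square function fails to see.

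Orthogonality gives the inequality with $n^{(d-1)/2}$ in the denominator. This is the argument of Roth \cite{Ro}, who showed that $M$ points have discrepancy at least $c(\log M)^{(d-1)/2}$. For $d=2$ the sharp discrepancy bound is due to Schmidt \cite{Sc} and the sharp Haar inequality to Talagrand \cite{Ta}. Hal\'asz \cite{Ha} and Temlyakov \cite{Te} gave proofs by Riesz products. For $d = 3$ Beck \cite{Be} improved Roth's bound by a power of $\log\log M$. Bilyk and Lacey \cite{BL} for $d=3$, and Bilyk, Lacey and Vagharshakyan \cite{BLV} for all $d$, improved the exponent by a small number $\eta(d)>0$, where $1/2$ is conjectured. For coefficients $\pm 1$ and $d=3$ the gain $1/8$ was reached by Bilyk, Lacey, Parissis and Vagharshakyan \cite{BLPV}. These are the strongest earlier results that we know of. Our gain is $1/2 - o(1)$, for arbitrary coefficients and for all $d$.

Like Hal\'asz and Temlyakov, we pair the sum with a positive test function. In three or more parameters a Riesz product has unwanted Haar coefficients, since two rectangles of equal volume and different shape can share a side. We replace the product by a recursion that prescribes the conditional cumulant of top order on every rectangle, and the difficulty is then to prove positivity. This is a problem of non-homogeneous multi-parameter analysis. In contrast to the theory of Hyt\"onen and Martikainen \cite{HM}, the measure is not a product, so its conditional expectations do not commute. Proposition \ref{localglobal} serves as a substitute for commutation.

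Some ingredients have well-known relatives. Describing a law by conditional correlations is the idea behind the vines of Bedford and Cooke \cite{BC}. The recursion for the cumulants resembles the moment equations of Eldan's stochastic localization \cite{El}. We also use the logarithmic bound for triangular truncation, see Kwapie\'n and Pe\l czy\'nski \cite{KP}, and the matrix Freedman inequality in the form given by Tropp \cite{Tr}. Once the test function is available, the passage to discrepancy and to the Brownian sheet follows \cite{Ro, Ha, Ta, BL}.

\section{Definitions, strategy and the main theorems}\label{sec:def}
\subsection*{Haar functions}
Fix $d \ge 3$ and let $[d] = \{1, \ldots, d\}$. Functions are real and defined on $[0,1)^d$. The positive constants $c$ and $C$, and those implicit in $\lesssim$ and $\sim$, depend only on $d$.

For a dyadic interval $I$ with left and right halves $I_l$ and $I_r$ let $h_I = \chi_{I_l} - \chi_{I_r}$. For $R = I_1 \times \cdots \times I_d$ let $h_R = h_{I_1} \otimes \cdots \otimes h_{I_d}$. Given $r \in \Z_+^d$, where $\Z_+ = \{0,1,\ldots\}$, put $|r| = r_1 + \cdots + r_d$. Let $\D_r$ be the family of dyadic rectangles with $|I_s| = 2^{-r_s}$ for all $s$. It generates a $\sigma$-algebra $\F_r$ with conditional expectation $\E_r$. The Rademacher functions
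\begin{displaymath}
\rho^s_u(x) = \sum_{|I| = 2^{-u}} h_I(x_s), \qquad s \in [d], \ u \in \Z_+,
\end{displaymath}
are independent signs, and $\F_r$ is generated by the $\rho^s_u$ with $u < r_s$. For $S \subset [d]$ let $\rho^S_r = \prod_{s \in S} \rho^s_{r_s}$. A family of functions $A(r)$ is \emph{adapted} if each $A(r)$ is $\F_r$-measurable.

Inequalities between multi-indices are understood coordinatewise. We write $e_t$ for the unit vectors, and $r^{t \to u}$ for $r$ with its $t$th coordinate replaced by $u$.

\subsection*{Conditional cumulants}
Fix $N = 2^k$, $k \ge 1$, and put
\begin{displaymath}
\Gamma = \{0, \ldots, N-1\}, \qquad \Gamma_0 = \{0, \ldots, N-2\}, \qquad \nu = (N-1, \ldots, N-1).
\end{displaymath}
We call a function
\begin{displaymath}
\Psi = 1 + \sum_{r \in \Gamma_0^d} a(r) \rho^{[d]}_r = 1 + \sum_{r \in \Gamma_0^d} \sum_{R \in \D_r} a_R h_R
\end{displaymath}
\emph{admissible} if none of the functions $\Psi_r := \E_r \Psi$ has a zero. Here $a$ is adapted and $a_R$ is the value of $a(r)$ on $R$. We set $a(r) = 0$ for $r \notin \Gamma_0^d$. An admissible function may change sign. Its conditional moments and cumulants are
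\begin{displaymath}
\mu_S(r) = \frac{\E_r(\Psi \rho^S_r)}{\Psi_r}, \qquad \kappa_S(r) = \sum_{\pi} c_\pi \prod_{B \in \pi} \mu_B(r), \qquad r \in \Gamma^d.
\end{displaymath}
In the second formula $S \ne \emptyset$, the sum runs over the partitions $\pi$ of $S$, and $c_\pi = (-1)^{|\pi|-1}(|\pi|-1)!$. Moments and cumulants are adapted. We abbreviate $m_t = \kappa_{\{t\}} = \mu_{\{t\}}$.

Computing one variable at a time, we find for $S \neq \emptyset$ that
\begin{equation}\label{moments}
\Psi_r = 1 + \sum_{p:\ p_s < r_s \ \forall s} a(p)\rho^{[d]}_p, \qquad
\Psi_r \mu_S(r) = \sum_{\substack{p:\ p_s = r_s,\ s \in S \\ \phantom{p:\ } p_s < r_s,\ s \notin S}} a(p) \rho_p^{[d] \setminus S}.
\end{equation}
In particular,
\begin{equation}\label{boundary}
\kappa_S(r) = 0 \ \text{ if $r_t = 0$ for some $t \notin S$, or $r_s = N-1$ for some $s \in S$.}
\end{equation}
Any integrable $g$ satisfies $\E_{r+e_t} g = \E_r g + \rho^t_{r_t} \E_r(g\rho^t_{r_t})$. Hence
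\begin{equation}\label{step}
\Psi_{r+e_t} = \Psi_r \big(1 + m_t(r)\rho^t_{r_t}\big).
\end{equation}
Admissibility implies $m_t(r) \neq \pm 1$, so we may define
\begin{displaymath}
\eta_t(r) = \rho^t_{r_t} - m_t(r), \qquad \omega_t(r) = \frac{\rho^t_{r_t}}{1 + m_t(r)\rho^t_{r_t}} = \frac{\eta_t(r)}{1-m_t(r)^2}.
\end{displaymath}

\subsection*{The basic recursion}
\begin{prop}\label{recursion}
Let $\Psi$ be admissible, $\emptyset \ne S \subset [d]$, $t \notin S$ and $r, r+e_t \in \Gamma^d$. Then
\begin{displaymath}
\kappa_S(r+e_t) - \kappa_S(r) = \sum_\pi c_\pi\, \omega_t(r)^{|\pi|} \prod_{B \in \pi} \kappa_{B \cup \{t\}}(r),
\end{displaymath}
where $\pi$ runs over the partitions of $S$.
\end{prop}
\begin{proof}
Write $\rho = \rho^t_{r_t}$. Quantities with no argument are evaluated at $r$. The formula for $\E_{r+e_t}$ gives
\begin{displaymath}
\mu_B(r+e_t) = \frac{\mu_B + \rho\, \mu_{B \cup \{t\}}}{1 + \rho\, m_t}, \qquad t \notin B.
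\end{displaymath}
Take commuting variables $\zeta_1, \ldots, \zeta_d$ with $\zeta_s^2 = 0$, and let $\zeta^B = \prod_{s \in B}\zeta_s$. The definition of the cumulants says that $\sum_{B \ne \emptyset} \kappa_B \zeta^B = \log \sum_B \mu_B \zeta^B$. Put
\begin{displaymath}
K' = \sum_{\emptyset \ne B \not\ni t} \kappa_B \zeta^B, \qquad K'' = \sum_{\emptyset \ne B \not\ni t} \kappa_{B \cup \{t\}} \zeta^B.
\end{displaymath}
Then $\sum_B \mu_B \zeta^B = e^{K'}(1 + \zeta_t(m_t + K''))$, and therefore
\begin{displaymath}
\sum_{B \not\ni t} \mu_B(r+e_t)\zeta^B = e^{K'}\, \frac{1 + \rho(m_t + K'')}{1 + \rho\, m_t} = e^{K'}(1 + \omega_t K'').
\end{displaymath}
Take logarithms and compare the coefficients of $\zeta^S$.
\end{proof}

The cumulant of top order can be chosen freely.
\begin{lem}\label{existence}
Let $\gamma(r)$, $r \in \Gamma_0^d$, be adapted. For all but finitely many $\beta \in \R$ there is an admissible $\Psi$ with $\kappa_{[d]}(r) = \beta\gamma(r)$ for all $r \in \Gamma_0^d$.
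\end{lem}
\begin{proof}
By \eqref{moments} the requirement is
\begin{equation}\label{solve}
a(r) = \Psi_r \Big( \beta\gamma(r) - \sum_{|\pi| \ge 2} c_\pi \prod_{B \in \pi} \mu_B(r) \Big),
\end{equation}
where $\pi$ runs over partitions of $[d]$. The right side involves only the $a(p)$ with $p \le r$, $p \ne r$. We solve by induction on $|r|$. On each atom of $\F_r$ the solution $a(r)$ is a rational function of $\beta$ that vanishes at $\beta = 0$. So each value of each $\Psi_r$ is a rational function that equals $1$ at $\beta=0$. Finitely many rational functions occur, and it suffices to avoid their poles and the zeros of the $\Psi_r$.
\end{proof}

\subsection*{Flattenings}
Let $T$ be a function of a finite set $S$ of variables, each ranging over $\Gamma$. A splitting of $S$ into two non-empty parts, used as row and column variables, turns $T$ into a matrix. We call this matrix a \emph{flattening} of $T$. If $|S| \ge 2$, let $\|T\|_{\fl}$ be the largest $\ell^2 \to \ell^2$ norm of a flattening. If $|S| \le 1$, let $\|T\|_{\fl} = \max|T|$. For example, at each point $x$ the map $r \mapsto \kappa_{[d]}(r)(x)$ is a function of $d$ such variables.

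\subsection*{Strategy and formulation of the main theorems}
To test $\sum \alpha_R h_R$, we prescribe the top cumulant to be $\beta \operatorname{sgn} \alpha_R$ on the rectangles of volume $2^{-n}$, and zero on all other rectangles. The resulting $\Psi$ has exactly the desired Haar coefficients down to the volume $2^{-n}$. The tensor $\kappa_{[d]}$ is supported on the hyperplane $|r| = n$, so its flattenings have norm $\lesssim \beta n^{(d-2)/2}$ regardless of the signs. The core of the paper is that small flattenings make $\Psi$ almost a probability density.

\begin{prop}\label{positivity}
There is $c_0 = c_0(d) > 0$ with the following property. Let $\Psi$ be admissible, and suppose that $\|\kappa_{[d]}\|_{\fl} \le c_0 k^{-4(d-1)}$ at every point. Then there is $\Omega \in \F_\nu$ such that $|m_t(r)| \le 1/2$ on $\Omega$ for all $t \in [d]$ and $r \in \Gamma^d$, and
\begin{displaymath}
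\int_\Omega \Psi \ge 1 - N^{-d-1}.
\end{displaymath}
\end{prop}

We prove this by showing that the cumulants of all orders have small flattenings. In Proposition \ref{recursion} the terms with $|\pi| \ge 2$ are at least quadratic and are harmless. The term with $|\pi|=1$ needs cancellation. We rewrite it as a sum of $d$ one-parameter martingales and a small remainder, each martingale living under its own probability measure. These $d$ measures agree with $\Psi$ where the cumulants are small. This leads to our main theorem.

\begin{thm}\label{main}
Let $d \ge 3$ and $n \ge 2$. For all real coefficients $\alpha_R$,
\begin{displaymath}
\sum_{|R| = 2^{-n}} |\alpha_R||R| \lesssim n^{(d-2)/2}(\log n)^{4(d-1)} \Big\| \sum_{|R| \ge 2^{-n}} \alpha_R h_R \Big\|_\infty .
\end{displaymath}
\end{thm}

The same test function gives two further results. For a set $\mathcal P$ of $M$ points in $[0,1)^d$ define the discrepancy function
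\begin{displaymath}
D(x) = \#\{y \in \mathcal P\colon y_s < x_s \text{ for all } s\} - M x_1 \cdots x_d.
\end{displaymath}

\begin{thm}\label{discrepancy}
Let $d \ge 3$, and let $M$ be large enough in terms of $d$. Then every set of $M$ points satisfies
\begin{displaymath}
\|D\|_\infty \gtrsim \frac{(\log M)^{d/2}}{(\log\log M)^{4(d-1)}}.
\end{displaymath}
\end{thm}

\begin{thm}\label{sheet}
Let $\mathbb B$ be the Brownian sheet on $[0,1]^d$, $d \ge 3$. For small $\delta > 0$,
\begin{displaymath}
-\log \Prob(\|\mathbb B\|_\infty \le \delta) \gtrsim \frac{1}{\delta^2}\, \frac{(\log(1/\delta))^{2d-1}}{(\log\log(1/\delta))^{8(d-1)}}.
\end{displaymath}
\end{thm}

\begin{rem}
The number of $r$ with $|r| = n$ is $\sim n^{d-1}$. For independent random signs $\alpha_R$, $|R|=2^{-n}$, Hoeffding's inequality and a union bound over $2^{d(n+1)}$ cubes give $\|\sum \alpha_R h_R\|_\infty \lesssim n^{d/2}$ with positive probability. So the power of $n$ in Theorem \ref{main} is sharp.

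Dunker, K\"uhn, Lifshits and Linde \cite{DKLL} proved that the left side in Theorem \ref{sheet} is $\lesssim \delta^{-2}(\log(1/\delta))^{2d-1}$. So the exponent $2d-1$ is sharp as well.

We do not claim that Theorem \ref{discrepancy} is sharp. The best constructions we know of have discrepancy of order $(\log M)^{d-1}$.
\end{rem}

Sections \ref{sec:arrays}--\ref{sec:pos} prove Proposition \ref{positivity}. The three theorems are deduced from it in Sections \ref{sec:test}--\ref{sec:sheet}.

\section{Arrays}\label{sec:arrays}
The cumulant $\kappa_S(r)$ is a tensor in the variables $r_s$, $s \in S$, but it also depends on the other coordinates of $r$. We need a norm that tolerates this dependence.

An \emph{array} is a real function of finitely many variables, each ranging over $\Gamma$. Binary digits identify $\Gamma$ with the group $(\Z/2\Z)^k$, whose characters take the values $\pm 1$. Let $S$ be a set of variables of an array $A$. We call these variables \emph{active} and the others \emph{passive}. Expand $A = \sum_\phi A_\phi\, \phi$, where $\phi$ runs over the characters in the passive variables and $A_\phi$ depends only on the active ones. Define
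\begin{displaymath}
\|A\|_S = \sum_\phi \|A_\phi\|_{\fl}.
\end{displaymath}
A set $S \subset [d]$ stands for the variables $r_s$, $s \in S$. When the entries of $A$ are functions on $[0,1)^d$, the norm is taken at each point separately.

\begin{lem}\label{algebra}
Let $A$ and $A'$ be arrays in the same variables.
\begin{itemize}
\item[(i)] We have $|A| \le \|A\|_S$. Fixing the value of a variable, and removing it from $S$ if it is active, does not increase the norm. Adding a passive variable on which $A$ does not depend preserves the norm.
\item[(ii)] If $S = \emptyset$ or $|S \cap S'| = 1$, then $\|AA'\|_{S \cup S'} \le \|A\|_S\|A'\|_{S'}$.
\item[(iii)] If $S \cap S' = \{u\}$ and $|S|, |S'| \ge 2$, then
\begin{displaymath}
\Big\|\sum_{u \in \Gamma} AA'\Big\|_{(S \cup S') \setminus \{u\}} \le \|A\|_S\|A'\|_{S'}.
\end{displaymath}
\item[(iv)] The array $\chi_{\{u<w\}}$ satisfies $\|\chi_{\{u<w\}}\|_\emptyset \le k$.
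\end{itemize}
\end{lem}
\begin{proof}
Part (i) follows from the definition, since passing to a submatrix does not increase the operator norm.

For (ii) and (iii), expand both arrays in characters. A character is a product of signs that each depend on one variable, and multiplying by such a sign preserves $\|\cdot\|_{\fl}$. By the triangle inequality we may thus assume that $A$ depends only on the variables in $S$, and $A'$ only on those in $S'$. If one of these sets has at most one element, then (ii) is clear. So assume that $S \cap S' = \{u\}$, $|S|, |S'| \ge 2$ and $\|A\|_{\fl} = \|A'\|_{\fl} = 1$.

A flattening splits $S \setminus \{u\}$ into row variables $P$ and column variables $Q$, one of which may be empty. It likewise splits $S' \setminus \{u\}$ into $P'$ and $Q'$. For fixed $u$ we obtain matrices $A_u$ and $A_u'$. They are submatrices of flattenings, so they have norm at most one. The block column $\operatorname{col}(A_u)$ is a flattening of $A$ if $Q \ne \emptyset$, and the block row $\operatorname{row}(A_u)$ is one if $P \neq \emptyset$. The same holds for $A'$.

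In (ii) we may assume, by transposing, that $u$ is a row variable. Then $Q \cup Q' \ne \emptyset$, say $Q \ne \emptyset$. The flattening is
\begin{displaymath}
\operatorname{col}(A_u \otimes A'_u) = \operatorname{diag}(I \otimes A_u') \operatorname{col}(A_u \otimes I),
\end{displaymath}
and its norm is at most one.

In (iii), the four sets $P \cup P'$, $Q \cup Q'$, $P \cup Q$ and $P' \cup Q'$ are non-empty. Hence $Q$ and $P'$ are both non-empty, or $P$ and $Q'$ are both non-empty. By symmetry assume the former. The flattening is then
\begin{displaymath}
\sum_u A_u \otimes A_u' = \operatorname{row}(I \otimes A_u')\operatorname{col}(A_u \otimes I),
\end{displaymath}
and again its norm is at most one.

For (iv), sort the pairs $u<w$ by the first binary digit in which they differ. This splits $\{u<w\}$ into $k$ cosets of subgroups of $\Gamma \times \Gamma$. The Fourier coefficients of the indicator of a coset have absolute sum one.
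\end{proof}

By (ii), the arrays with active set $\{t\}$ form a Banach algebra, in which $r \mapsto \rho^t_{r_t}$ has norm one. Summing geometric series, we get
\begin{equation}\label{inverse}
\|\omega_t\|_{\{t\}} \le 2 \quad \text{and} \quad \|(1-m_t^2)^{-1}\|_{\{t\}} \le 2 \quad \text{ wherever } \|m_t\|_{\{t\}} \le 1/2.
\end{equation}

\section{Martingale sums}
We use the following form of the matrix Freedman inequality \cite[Corollary 1.3]{Tr}. Let $X_v$ be a finite martingale difference sequence of $D_1 \times D_2$ matrices with $\|X_v\| \le b$. Suppose that the sums of the conditional expectations of $X_vX_v^T$ and of $X_v^TX_v$, given the past, both have norm at most $\sigma^2$. Then
\begin{equation}\label{freedman}
\Prob\Big( \Big\|\sum_v X_v\Big\| \ge \lambda \Big) \le (D_1+D_2)\exp\Big( -\frac{\lambda^2/2}{\sigma^2 + b\lambda/3}\Big).
\end{equation}

\begin{lem}\label{mart}
Let $(\G_v)_{v=0}^N$ be a filtration on a probability space. For $v \in \Gamma$ let $\xi_v$ be $\G_{v+1}$-measurable, with $|\xi_v| \le 2$ and $\E(\xi_v \,|\, \G_v) = 0$. Let $Z$ be a random array in at most $d+1$ variables, one of which is $v$. Assume that its entries with a given value of $v$ are $\G_v$-measurable. Let $S$ be a non-empty set of variables with $v \notin S$. Then, with probability at least $1 - N^{-4d}$,
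\begin{displaymath}
\Big\| \sum_{v \in \Gamma} \xi_v Z \Big\|_S \le Ck \|Z\|_{S \cup \{v\}}.
\end{displaymath}
\end{lem}
\begin{proof}
First let $Z_v$ be $\G_v$-measurable matrices with at most $N^d$ rows and columns. Put
\begin{displaymath}
\sigma_v^2 = \max\Big( \Big\|\sum_{u \le v} Z_uZ_u^T\Big\|, \Big\|\sum_{u \le v} Z_u^TZ_u\Big\| \Big).
\end{displaymath}
This is $\G_v$-measurable and increases with $v$. For $w \in \Gamma$ let
\begin{displaymath}
X^w = \sum_{v \ge w} \xi_v\, \sigma_w^{-1} Z_v\, \chi_{\{0 < \sigma_v \le 2\sigma_w\}},
\end{displaymath}
with $X^w = 0$ where $\sigma_w = 0$. Inequality \eqref{freedman} applies with $b = 4$ and $\sigma^2 = 16$. So, if $C$ is large, then with probability at least $1 - N^{-6d}$ we have $\|X^w\| \le Ck$ for all $w$.

Let $w_1$ be the first index with $\sigma_{w_1} > 0$, and let $w_{j+1}$ be the first index with $\sigma_{w_{j+1}} > 2\sigma_{w_j}$. Then $\sum_v \xi_v Z_v = \sum_j \sigma_{w_j}X^{w_j}$ and $\sum_j \sigma_{w_j} \le 2\sigma_{N-1}$. On the event above we therefore have
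\begin{equation}\label{selfnorm}
\Big\|\sum_v \xi_v Z_v\Big\| \le 2Ck\,\sigma_{N-1}.
\end{equation}

Now expand the array $Z$ in characters $\phi$ of its passive variables. The coefficients $Z_\phi$ inherit the measurability assumption. If $|S| \ge 2$, apply \eqref{selfnorm} to each $Z_\phi$ and each splitting of $S$ into rows and columns. If $|S| = 1$, apply it to each $Z_\phi$ and each value of the variable in $S$, with $1 \times 1$ matrices. In both cases $\sigma_{N-1}$ is the norm of a flattening of $Z_\phi$ or of a submatrix of one, so $\sigma_{N-1} \le \|Z_\phi\|_{\fl}$. There are at most $N^{2d}$ applications. It remains to sum over $\phi$.
\end{proof}

\section{Local/global}
Let $\Psi$ be admissible, and put
\begin{displaymath}
Y = \max_{S \ne \emptyset} \|\kappa_S\|_S, \qquad \mathcal O = \{ Y \le 1/(8dk) \}.
\end{displaymath}
By \eqref{step}, $\Psi$ is positive on $\mathcal O$. For a product measure, the difference $\eta_t(r)$ would depend on $r$ only through $r_t$. Here it is centered only with respect to the local $\sigma$-algebra $\F_r$, which changes from one entry of an array to the next. Nevertheless, sums against it behave on $\mathcal O$ like martingale sums.

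\begin{prop}\label{localglobal}
Let $\emptyset \ne S \subset [d]$ and $t \notin S$. Let $A(r)$, $r \in \Gamma^d$, be adapted, and define
\begin{displaymath}
J(r) = \sum_{u < r_t} \omega_t(r^{t \to u}) A(r^{t \to u}).
\end{displaymath}
There is $E \subset \mathcal O$ with $\int_E \Psi \le dN^{-4d}$ such that
\begin{displaymath}
\|J\|_S \le Ck^2 \|A\|_{S \cup \{t\}} \qquad \text{on } \mathcal O \setminus E.
\end{displaymath}
\end{prop}
\begin{proof}
We begin with the global martingale differences. For $s \in [d]$ let $\G^s_v$ be generated by all $\rho^l_u$ with $l \ne s$ or $u < v$. Note that $\F_r \subset \G^s_v$ if $r_s \le v$. Let $b^s_v$ equal $m_s(\nu^{s \to v})$ where this has modulus at most $1/2$, and zero elsewhere. Then $b^s_v$ is $\G^s_v$-measurable, and
\begin{displaymath}
d\Prob_s = \prod_{v \in \Gamma} (1 + b^s_v \rho^s_v)\,dx
\end{displaymath}
is a probability measure. Under $\Prob_s$ the functions $\xi^s_v = \rho^s_v - b^s_v$ satisfy the assumptions of Lemma \ref{mart} for the filtration $(\G^s_v)_v$. We have $\Psi_{\nu^{s \to 0}} = 1$ and $\Psi_\nu = \Psi$. So \eqref{step} shows that
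\begin{equation}\label{agree}
d\Prob_s = \Psi\,dx \quad \text{and} \quad \xi^s_v = \eta_s(\nu^{s \to v}) \quad \text{on } \mathcal O, \text{ for every } s.
\end{equation}

Next we express the local differences through the global ones. For $j \ne l$ let
\begin{displaymath}
g_{jl} = \frac{\kappa_{\{j,l\}}}{1-m_l^2}.
\end{displaymath}
This is adapted, and $g_{jl}(r) = 0$ if $r_l = N-1$. Proposition \ref{recursion} for the set $\{j\}$ gives
\begin{displaymath}
\eta_j(r) = \eta_j(r+e_l) + g_{jl}(r)\eta_l(r).
\end{displaymath}
Move from $r$ to $\nu^{j \to r_j}$ by raising the coordinates $l \ne j$ to $N-1$, one after another and in increasing order of $l$. The points on this path have the form $p = p(r,j,l,u)$, $u \ge r_l$, where
\begin{displaymath}
p_l = u, \qquad p_i = N-1 \ \text{ if $i<l$ and $i \ne j$}, \qquad p_i = r_i \ \text{ otherwise}.
\end{displaymath}
Observe that $p \ge r$ and $p_j = r_j$. For a family $f = (f_j)_{j \in [d]}$ of arrays in the variables $(r,v)$ define
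\begin{displaymath}
(\mathcal L f)_j(r,v) = \sum_{l \ne j} \sum_{u \in \Gamma} \chi_{\{u \ge r_l\}}\, g_{jl}(p) f_l(p,v).
\end{displaymath}
The operator $\mathcal L$ acts for each $v$ separately, so it also acts on families that do not depend on $v$. Summing along the path, we obtain
\begin{equation}\label{system}
\eta_j(r) = \eta_j(\nu^{j \to r_j}) + (\mathcal L\eta)_j(r).
\end{equation}

Let $\|f\| = \max_j \|f_j\|_{\{r_j,v\}}$. We claim that $\|\mathcal Lf\| \le \|f\|/2$ on $\mathcal O$. Regard the three factors in the definition of $\mathcal L$ as arrays in $(r,u,v)$. By Lemma \ref{algebra} and \eqref{inverse},
\begin{displaymath}
\|\chi_{\{u \ge r_l\}}\|_\emptyset \le 2k, \qquad \|g_{jl}(p)\|_{\{r_j,u\}} \le 2Y, \qquad \|f_l(p,v)\|_{\{u,v\}} \le \|f\|.
\end{displaymath}
Parts (ii) and (iii) of that lemma give $\|\mathcal Lf\| \le 4dkY\|f\|$, which proves the claim.

Let $U^s_j(r,v)$ equal $1$ if $j = s$ and $r_j = v$, and $0$ otherwise. Then $\|U^s\| = 1$. Let $V_j(r,v) = \eta_j(r)\chi_{\{v=0\}}$. On $\mathcal O$ we have $|\eta_j| \le 2$, and so $\|V\| \le 2N^d$. Define, at every point of $[0,1)^d$,
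\begin{displaymath}
L^s = \sum_{q=0}^{dk} \mathcal L^q U^s, \qquad V' = \mathcal L^{dk+1}V.
\end{displaymath}
On $\mathcal O$ we have $\|L^s\| \le 2$ and $\|V'\| \le 1$. Iterating \eqref{system} and using \eqref{agree}, we get
\begin{equation}\label{expansion}
\eta_t(r) = \sum_{s \in [d]} \sum_{v \in \Gamma} L^s_t(r,v)\,\xi^s_v + V'_t(r,0) \qquad \text{on } \mathcal O.
\end{equation}

The coefficients in this expansion are predictable. To see this, say that a family $f$ is $s$-predictable if every $f_j(r,v)$ is $\G^s_v$-measurable, and vanishes when $r_s > v$. The family $U^s$ is $s$-predictable. If $f$ is $s$-predictable, then only terms with $r_s \le p_s \le v$ contribute to $(\mathcal Lf)_j(r,v)$. For these terms $g_{jl}(p)$ is $\G^s_v$-measurable, so $\mathcal Lf$ is $s$-predictable. Hence $L^s$ is $s$-predictable.

Finally, let
\begin{displaymath}
A'(r,w) = \chi_{\{r_t<w\}}\frac{A(r)}{1-m_t(r)^2},
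\end{displaymath}
so that $J(r^{t \to w}) = \sum_{r_t} A'(r,w)\eta_t(r)$. The function $A'(r,w)$ is $\F_r$-measurable, and $\|A'\|_{S \cup \{t\}} \le 2k\|A\|_{S \cup \{t\}}$ on $\mathcal O$. Put
\begin{displaymath}
Z^s = \sum_{r_t} A'(r,w)L^s_t(r,v), \qquad Z' = \sum_{r_t} A'(r,w)V'_t(r,v).
\end{displaymath}
These are arrays in the $d+1$ variables $(r_l)_{l \ne t}$, $w$ and $v$. By Lemma \ref{algebra}(iii), their norms with active set $S \cup \{v\}$ are at most $4k\|A\|_{S \cup \{t\}}$ on $\mathcal O$. By \eqref{expansion},
\begin{displaymath}
J(r^{t \to w}) = \sum_{s \in [d]} \sum_{v \in \Gamma} \xi^s_v Z^s + Z'|_{v=0} \qquad \text{on } \mathcal O.
\end{displaymath}
The last term is bounded by Lemma \ref{algebra}(i). Only indices with $r_s \le v$ contribute to $Z^s$, so the entries of $Z^s$ with a given $v$ are $\G^s_v$-measurable. Lemma \ref{mart}, applied under $\Prob_s$, bounds the $s$th sum outside a set $E_s$ with $\Prob_s(E_s) \le N^{-4d}$. Let $E = \mathcal O \cap \bigcup_s E_s$. By \eqref{agree},
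\begin{displaymath}
\int_E \Psi \le \sum_{s \in [d]} \Prob_s(\mathcal O \cap E_s) \le dN^{-4d}. \qedhere
\end{displaymath}
\end{proof}

\section{Positivity}\label{sec:pos}
We now prove Proposition \ref{positivity}. Write $\theta = c_0k^{-4(d-1)}$. Proposition \ref{localglobal} gives information only where the cumulants are already small. We therefore build $\Psi$ one digit of $x_1$ at a time.

For $i \in \Gamma$ let $\Psi^{(i)} = \E_{\nu^{1 \to i}}\Psi$. This function is admissible, $\Psi^{(0)} = 1$ and $\Psi^{(N-1)} = \Psi$. We mark the objects attached to it with the superscript $(i)$. From \eqref{moments} we see that
\begin{equation}\label{stopped}
\kappa_S^{(i)}(r) = \begin{cases} \chi_{\{r_1<i\}}\,\kappa_S(r), & 1 \in S, \\ \kappa_S(r^{1 \to \min(r_1,i)}), & 1 \notin S. \end{cases}
\end{equation}
Let $Y_i = \max_S \|\kappa^{(i)}_S\|_S$. For $i \le N-2$ put
\begin{displaymath}
\tilde\kappa_S = \begin{cases} \kappa_S^{(i+1)}, & 1 \in S, \\ \kappa_S^{(i)}, & 1 \notin S, \end{cases} \qquad
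W_{i,j} = \max_{|S|=j}\|\tilde\kappa_S\|_S, \qquad W_i = \max_{1 \le j \le d} W_{i,j}.
\end{displaymath}
By \eqref{stopped}, $W_i$ is $\F_{\nu^{1 \to i}}$-measurable. The same formula and Lemma \ref{algebra}(ii) give $\|\kappa^{(i)}_S\|_S \le \|\tilde\kappa_S\|_S$ and $W_{i,d} \le \theta$. In particular $Y_i \le W_i$.

\begin{lem}\label{forward}
Wherever $W_i \le 1/2$, we have $Y_{i+1} \le CkW_i$.
\end{lem}
\begin{proof}
Only the sets $S \not\ni 1$ need an argument. For these, \eqref{stopped} and Proposition \ref{recursion} give
\begin{displaymath}
\kappa_S^{(i+1)}(r) = \kappa^{(i)}_S(r) + \chi_{\{i<r_1\}}\Delta(r^{1 \to i}), \qquad
\Delta = \sum_\pi c_\pi \big(\omega_1^{(i+1)}\big)^{|\pi|}\prod_{B \in \pi}\kappa^{(i+1)}_{B \cup \{1\}}.
\end{displaymath}
By Lemma \ref{algebra}(ii) and \eqref{inverse} we have $\|\Delta\|_{S \cup \{1\}} \le CW_i$. Parts (i), (ii) and (iv) of the same lemma finish the proof.
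\end{proof}

\begin{lem}\label{improve}
There are constants $c_1, C_1$, depending only on $d$, such that the following holds with $\tau = c_1k^{3-2d} \le 1/(8dk)$. For each $i \le N-2$ there is $E_i \subset \{Y_i \le \tau\}$ with $\int_{E_i}\Psi^{(i)} \le d2^dN^{-4d}$ such that
\begin{displaymath}
W_i \le C_1k^{2d-2}\theta \qquad \text{on } \{Y_i \le \tau\} \setminus E_i.
\end{displaymath}
\end{lem}
\begin{proof}
Let $1 \le j = |S| < d$, and choose $t \notin S$. For $\emptyset \ne B \subset S$ let $K_B = \kappa^{(i+1)}_{B \cup \{t\}}$ if $1 \in B$, and $K_B = \kappa^{(i)}_{B \cup \{t\}}$ otherwise. We claim that
\begin{equation}\label{summed}
\tilde\kappa_S(r^{t \to w}) = \sum_\pi c_\pi \sum_{r_t \in \Gamma} \chi_{\{r_t<w\}}\, \omega_t^{(i)}(r)^{|\pi|} \prod_{B \in \pi}K_B(r),
\end{equation}
where $\pi$ runs over the partitions of $S$. If $1 \notin S$, this is Proposition \ref{recursion} for $\Psi^{(i)}$, summed over $r_t$ with the help of \eqref{boundary}. If $1 \in S$, then $t \ne 1$, and we use the same identity for $\Psi^{(i+1)}$. Both sides of \eqref{summed} vanish for $r_1 > i$. For $r_1 \le i$, the quantities $\omega_t$ and $\kappa_{B \cup \{t\}}$ with $1 \notin B$ are the same for $\Psi^{(i)}$ and $\Psi^{(i+1)}$. This proves the claim.

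We estimate \eqref{summed} on $\{Y_i \le \tau\}$. To the term with $|\pi| = 1$ apply Proposition \ref{localglobal}, with $\Psi^{(i)}$ in place of $\Psi$ and with $A = K_S$. Outside an exceptional set, this term has norm at most $Ck^2W_{i,j+1}$. Let $E_i$ be the union over $S$ of the exceptional sets, intersected with $\{Y_i \le \tau\}$.

In a term with $|\pi| \ge 2$, every factor $K_B$ has norm at most $W_i$ with active set $B \cup \{t\}$. All but at most one of them have norm at most $Y_i$. We multiply all the factors except the last $K_B$ by Lemma \ref{algebra}(ii), and then sum over $r_t$ by Lemma \ref{algebra}(iii). With \eqref{inverse} and Lemma \ref{algebra}(iv), this bounds the term by $CkY_iW_i$.

Thus, on $\{Y_i \le \tau\} \setminus E_i$,
\begin{displaymath}
W_{i,j} \le Ck^2W_{i,j+1} + CkY_iW_i, \qquad 1 \le j < d.
\end{displaymath}
Iterating downwards from $W_{i,d} \le \theta$ gives
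\begin{displaymath}
W_i \le Ck^{2d-2}\theta + Ck^{2d-3}Y_iW_i.
\end{displaymath}
Since $W_i$ is finite, the last term can be absorbed if $c_1$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{positivity}]
Let $\Omega_{-1} = [0,1)^d$, and for $0 \le i \le N-2$ let
\begin{displaymath}
\Omega_i = \Omega_{i-1} \cap \{W_i \le C_1k^{2d-2}\theta\} \in \F_{\nu^{1 \to i}}.
\end{displaymath}
If $c_0$ is small, Lemma \ref{forward} shows that on $\Omega_i$ we have
\begin{displaymath}
Y_{i+1} \le CC_1k^{2d-1}\theta = CC_1c_0k^{3-2d} \le \tau.
\end{displaymath}
Also $Y_0 = 0$. Hence $\Omega_{i-1} \subset \{Y_i \le \tau\}$ for all $i \in \Gamma$, and Lemma \ref{improve} gives $\Omega_{i-1} \setminus \Omega_i \subset E_i$ for $i \le N-2$. The function $\Psi^{(i)}$ is positive on $E_i$, and $\E_{\nu^{1 \to i}}\Psi^{(i+1)} = \Psi^{(i)}$. Therefore
\begin{displaymath}
\int_{\Omega_i}\Psi^{(i+1)} = \int_{\Omega_i}\Psi^{(i)} \ge \int_{\Omega_{i-1}}\Psi^{(i)} - d2^dN^{-4d}.
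\end{displaymath}
Let $\Omega = \Omega_{N-2}$. Summing over $i$ and using $d2^d \le N^{2d}$, we get $\int_\Omega\Psi \ge 1 - N^{1-2d} \ge 1 - N^{-d-1}$. On $\Omega$ we have $|m_t(r)| \le Y_{N-1} \le \tau \le 1/2$.
\end{proof}

\section{The test function}\label{sec:test}
From now on $n$ is large in terms of $d$. Let $N = 2^k$ satisfy $2n \le N < 4n$, and put
\begin{displaymath}
j_0 = \lceil (d+1)\log_2 n\rceil, \qquad \ell = dj_0.
\end{displaymath}
Then $n + \ell + d \le N-2$. Let signs $\epsilon_R = \pm 1$ be given for $|R| = 2^{-n}$. Define $\gamma(r) = \sum_{R \in \D_r}\epsilon_R\chi_R$ if $|r| = n$, and $\gamma(r) = 0$ otherwise.

A flattening of $\gamma$ with $q$ row variables has at most $N^{d-q-1}$ non-zero entries in each row, and at most $N^{q-1}$ in each column. By Schur's test, $\|\gamma\|_{\fl} \le N^{(d-2)/2}$. Lemma \ref{existence} provides a number $\beta$ with
\begin{displaymath}
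\tfrac12 c_0k^{-4(d-1)}N^{-(d-2)/2} \le \beta \le c_0k^{-4(d-1)}N^{-(d-2)/2}
\end{displaymath}
and an admissible $\Psi$ with $\kappa_{[d]} = \beta\gamma$. Note that
\begin{equation}\label{beta}
\beta \sim n^{-(d-2)/2}(\log n)^{-4(d-1)}.
\end{equation}
Proposition \ref{positivity} gives a set $\Omega$, and our test function is $\psi = \Psi\chi_\Omega$. It is non-negative and $\F_\nu$-measurable.

\begin{lem}\label{near}
Let $|r| \le n+\ell+d$ and $R \in \D_r$. Then $1/2 \le \Psi_r \le 2$, and $\Psi_r = 1$ if $|r| \le n$. Moreover,
\begin{displaymath}
a_R = 0 \ \text{ if } |r|<n, \qquad a_R = \beta\epsilon_R \ \text{ if } |r|=n, \qquad |a_R| \le \beta n^{-1/4} \ \text{ if } |r|>n.
\end{displaymath}
\end{lem}
\begin{proof}
We use induction on $|r|$, together with \eqref{moments} and \eqref{solve}. If $|r| \le n$, then all the $a(p)$ with $p \le r$, $p \ne r$, vanish. So $\Psi_r = 1$, $\mu_B(r) = 0$ for $\emptyset \ne B \ne [d]$, and $a(r) = \beta\gamma(r)$.

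Let $|r|>n$. At most $J = (\ell+d+1)^d$ indices $p \le r$ satisfy $|p| \ge n$, and $|a(p)| \le \beta$ for $p \le r$, $p \ne r$. Since $d \ge 3$, we have $\beta \lesssim n^{-1/2}$, whereas $J \lesssim (\log n)^d$. Thus $|\Psi_r - 1| \le J\beta \le 1/2$ and $|\mu_B(r)| \le 2J\beta$ for $\emptyset \ne B \ne [d]$. Now \eqref{solve} gives $|a(r)| \le CJ^2\beta^2 \le \beta n^{-1/4}$.
\end{proof}

\begin{lem}\label{defect}
We have $\int\psi \le 1$. If $|r| \le n+\ell+d$, then $0 \le \E_r\psi \le \Psi_r$, and the numbers $e(R) = \int_R(\Psi - \psi)$, $R \in \D_r$, satisfy
\begin{displaymath}
e(R) \ge 0, \qquad \sum_{R \in \D_r}e(R) \le N^{-d-1}.
\end{displaymath}
If in addition $p \ge r$, $|p| \le n+\ell+d$, and $\varphi$ is $\F_p$-measurable with $|\varphi| \le \chi_R$, then $|\langle\varphi, \Psi-\psi\rangle| \le e(R)$.
\end{lem}
\begin{proof}
Choose an increasing lattice path from $r$ to $\nu$. Multiply the factors $1 + m_t\rho^t$ from \eqref{step} along this path, replacing $m_t$ by zero where $|m_t| > 1/2$. The product $\Pi$ is positive, $\E_r\Pi = 1$, and $\Psi = \Psi_r\Pi$ on $\Omega$. Since $\Psi_r > 0$ everywhere, we have $\psi \le \Psi_r\Pi$, and hence $\E_r\psi \le \Psi_r$. The case $r=0$ gives $\int\psi \le 1$.

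The sum of the $e(R)$ is $1 - \int\psi \le N^{-d-1}$. The last claim follows from $\E_p(\Psi-\psi) \ge 0$.
\end{proof}

In particular, $|\langle h_R, \Psi-\psi\rangle| \le e(R)$ whenever $|R| \ge 2^{-n-\ell}$. At most $N^d$ shapes $r$ are involved, so
\begin{equation}\label{error}
\sum_{|R| \ge 2^{-n-\ell}}|\langle h_R, \Psi-\psi\rangle| \le 1/N.
\end{equation}

\section{Haar sums}
\begin{proof}[Proof of Theorem \ref{main}]
Let $F = \sum_{|R| \ge 2^{-n}}\alpha_Rh_R$. Each coefficient satisfies $|\alpha_R| \le \|F\|_\infty$. This proves the theorem for bounded $n$, so we may assume that $n$ is large. Choose $\epsilon_R$ so that $\epsilon_R\alpha_R = |\alpha_R|$. By Lemmas \ref{near} and \ref{defect} and by \eqref{error},
\begin{displaymath}
\beta\sum_{|R|=2^{-n}}|\alpha_R||R| = \langle F,\Psi\rangle = \langle F,\psi\rangle + \sum_{|R| \ge 2^{-n}}\alpha_R\langle h_R,\Psi-\psi\rangle \le 2\|F\|_\infty.
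\end{displaymath}
The theorem follows from \eqref{beta}.
\end{proof}

\section{Discrepancy}
\begin{proof}[Proof of Theorem \ref{discrepancy}]
Choose $n$ with $2M \le 2^n < 4M$, and let $D_R = \langle D,h_R\rangle/|R|$. A point $y \in \mathcal P$ contributes $\prod_s\int_{y_s}^1h_{I_s}$ to $\langle D,h_R\rangle$. This vanishes unless $y \in R$, and has modulus at most $|R|$. The function $Mx_1\cdots x_d$ contributes a term of modulus $4^{-d}M|R|^2$. Consequently,
\begin{equation}\label{upper}
\sum_{R \in \D_r}|D_R| \le 2M \qquad \text{for every } r.
\end{equation}
If $|r| = n$, then at least half of the rectangles in $\D_r$ contain no point of $\mathcal P$. Hence
\begin{displaymath}
\sum_{|R|=2^{-n}}|D_R||R| \gtrsim n^{d-1}.
\end{displaymath}

Choose $\epsilon_R$ so that $\epsilon_RD_R = |D_R|$. Let $D^\circ = \sum_R D_Rh_R$. This is obtained from $D$ by subtracting the mean in each variable in turn, so $\|D^\circ\|_\infty \le 2^d\|D\|_\infty$. We have the finite expansion
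\begin{displaymath}
\langle D^\circ,\psi\rangle = \sum_{|R| \ge 2^{-n-\ell}}D_Ra_R|R| - \sum_{|R| \ge 2^{-n-\ell}}D_R\langle h_R,\Psi-\psi\rangle + \sum_{|R|<2^{-n-\ell}}D_R\langle h_R,\psi\rangle.
\end{displaymath}
By Lemma \ref{near} and \eqref{upper}, the first sum is at least
\begin{displaymath}
c\beta n^{d-1} - \beta n^{-1/4}\sum_{|r|>n}2M2^{-|r|} \ge c\beta n^{d-1} - C\beta n^{d-5/4} \gtrsim \beta n^{d-1}.
\end{displaymath}
By \eqref{error}, the second sum has modulus at most $\|D\|_\infty$.

In the third sum only shapes $r \in \Gamma^d$ contribute. Each $R$ there lies in a dyadic rectangle of volume $2^{-n-\ell}$, so Lemmas \ref{near} and \ref{defect} give $|\langle h_R,\psi\rangle| \le 2^{1-n-\ell}$. By \eqref{upper}, the third sum has modulus at most $4MN^d2^{-n-\ell} \le 1$.

We conclude that $\beta n^{d-1} \lesssim \|D\|_\infty + 1$. The theorem follows from \eqref{beta}, since $n \sim \log M$.
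\end{proof}

\section{The Brownian sheet}\label{sec:sheet}
\begin{proof}[Proof of Theorem \ref{sheet}]
The functions $u_I = |I|^{-1/2}(h_{I_l} - h_{I_r})$ are orthonormal. Put $\varphi_I(x) = |I|^{-1/2}\int_0^xu_I$. Then $|\varphi_I| \le \chi_I$, the Lipschitz constant of $\varphi_I$ is $1/|I|$, and
\begin{displaymath}
\int\varphi_I = 0, \qquad \langle\varphi_I,h_I\rangle = |I|/8.
\end{displaymath}
Let $u_R$ and $\varphi_R$ be the tensor products. Realize $\mathbb B(x)$ as the white noise measure of $[0,x_1] \times \cdots \times [0,x_d]$, and let $g_R$ be the integral of $u_R$ against the noise. The $g_R$ are independent standard Gaussians, and
\begin{displaymath}
\mathbb B = 2^{-n/2}F + \mathbb B', \qquad F = \sum_{|R|=2^{-n}}g_R\varphi_R,
\end{displaymath}
where $\mathbb B'$ is independent of $F$. Anderson's inequality \cite{An} says that a centered Gaussian measure gives no more mass to a translate of a symmetric convex set than to the set itself. Thus
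\begin{equation}\label{anderson}
\Prob(\|\mathbb B\|_\infty \le \delta) \le \Prob(2^{-n/2}\|F\|_\infty \le \delta).
\end{equation}

Fix the values of the $g_R$, and construct $\psi$ from signs with $\epsilon_Rg_R = |g_R|$. Let $R \in \D_r$ with $|r| = n$. Put $p = r + (j_0,\ldots,j_0)$, so that $|p| = n+\ell$, and let $\tilde\varphi_R = \E_p\varphi_R$. We have $|\varphi_R - \tilde\varphi_R| \le d2^{-j_0}\chi_R$ and $\int_R\psi \le |R|$. By Lemma \ref{defect},
\begin{displaymath}
|\langle\varphi_R,\psi\rangle - \langle\tilde\varphi_R,\Psi\rangle| \le dn^{-d-1}|R| + e(R).
\end{displaymath}
The Haar expansion of $\tilde\varphi_R$ involves only rectangles $R' \subset R$, of at most $j_0^d$ shapes, all with $|R'| \ge 2^{-n-\ell}$. For each shape we have $\sum_{R'}|\langle\tilde\varphi_R,h_{R'}\rangle| \le |R|$. So Lemma \ref{near} gives
\begin{displaymath}
\epsilon_R\langle\tilde\varphi_R,\Psi\rangle \ge \beta|R|\big(8^{-d} - j_0^dn^{-1/4}\big).
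\end{displaymath}
For large $n$ it follows that $\epsilon_R\langle\varphi_R,\psi\rangle \ge c\beta|R| - e(R)$, and therefore
\begin{displaymath}
\|F\|_\infty \ge \langle F,\psi\rangle \ge c\beta2^{-n}\sum_R|g_R| - \sum_R|g_R|e(R).
\end{displaymath}

Let $H \sim n^{d-1}$ be the number of $r$ with $|r| = n$. There are $2^nH$ Gaussians. By Chernoff's bound, outside an event of probability at most $2\exp(-c2^nH)$ we have
\begin{displaymath}
\sum_R|g_R| \ge \tfrac12\, 2^nH, \qquad \sum_Rg_R^2 \le 4 \cdot 2^nH.
\end{displaymath}
Also $e(R) \le 2^{-n}$ and $\sum_Re(R) \le HN^{-d-1}$. By Cauchy--Schwarz, $\sum_R|g_R|e(R) \le 2HN^{-(d+1)/2}$, which is negligible compared with $\beta H$. So, outside the exceptional event,
\begin{displaymath}
2^{-n/2}\|F\|_\infty \ge \delta_n := c\,2^{-n/2}n^{d/2}(\log n)^{-4(d-1)}.
\end{displaymath}
Given a small $\delta$, take the largest $n$ with $\delta_n > \delta$. Then $\delta_n \sim \delta$ and $n \sim \log(1/\delta)$, so that
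\begin{displaymath}
2^nH \sim \delta^{-2}n^{2d-1}(\log n)^{-8(d-1)}.
\end{displaymath}
Together with \eqref{anderson}, this proves the theorem.
\end{proof}

\begin{rem}
The logarithmic loss comes from Lemma \ref{algebra}(iv) and Lemma \ref{mart}. We have not tried to minimize the exponent $4(d-1)$, and we do not know how to remove the loss.
\end{rem}

\end{document}
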